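# Klee's upper bound conjecture for Eulerian complexes is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1964 Klee conjectured that no Eulerian simplicial complex has more faces than the boundary of the cyclic polytope with the same dimension and number of vertices. We disprove this in every sufficiently large dimension. Counterexamples of dimension $d-1$ with $n$ vertices exist whenever $c_0d\le n\le d^2/2500$, where $c_0$ is an absolute constant. Klee's theorem that quadratically many vertices suffice is therefore optimal up to a constant factor. We also prove the conjecture above a threshold that depends on the dimension of the singular set.

## 1. Introduction

A pure simplicial complex $\Delta$ of dimension $d-1$ is *Eulerian* if
$$\tilde\chi(\operatorname{lk}G)=(-1)^{d-1-|G|}$$
for every face $G$, including the empty face. Write $f_i(\Delta)$ for its number of $i$-dimensional faces, and $f_i(n,d)$ for the same number for the cyclic $d$-polytope with $n$ vertices.

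**Conjecture (Klee [K1]).** Every Eulerian complex of dimension $d-1$ with $n$ vertices satisfies $f_i(\Delta)\le f_i(n,d)$ for all $i$.

### Previous results

Klee proved the conjecture when $n$ exceeds a threshold quadratic in $d$. It is also known for:

- boundaries of polytopes (McMullen [M]);
- homology spheres (Stanley [St]);
- Eulerian homology manifolds (Novik [N]);
- odd-dimensional Eulerian complexes with isolated singularities (Hersh and Novik [HN]);
- Eulerian complexes with *homologically isolated* singularities and $n\ge 3d-4$ (Novik and Swartz [NS]).

The survey [KN, §4.2] describes the general case as "wide open". I know of no later resolution.

### New results

**Theorem A.** There is an absolute constant $c_0$ such that the following holds whenever $c_0d\le n\le d^2/2500$.

1. If $d$ is even, some Eulerian complex $\Delta$ of dimension $d-1$ with $n$ vertices satisfies
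$$f_i(\Delta)>f_i(n,d)\qquad\text{for all } d/2\le i\le d-1 .$$
2. If $d$ is odd, then for each $i$ with $\lfloor d/2\rfloor\le i\le d-1$, some Eulerian complex $\Delta$ of dimension $d-1$ with $n$ vertices satisfies $f_i(\Delta)>f_i(n,d)$.

For smaller $i$ we have $f_i(n,d)=\binom n{i+1}$. So in this range of $n$, every nontrivial inequality in the conjecture fails.

**Theorem B.** Let $\Delta$ be pure of dimension $d-1$ with $n$ vertices, and let $1\le q<d$. Suppose that the link of every $q$-element face is Cohen–Macaulay over a fixed field. If
$$n\ge d+\max_{1\le j\le q}j(d-j),$$
then $h_i(\Delta)\le\binom{n-d+i-1}{i}$ for all $i\le d$. If $\Delta$ is also Eulerian, it satisfies Klee's conjecture.

In the terminology of Miller, Novik and Swartz [MNS], the hypothesis on links says that the singularity dimension is less than $q-1$. The case $q=2$ extends the bound $n\ge3d-4$ of [NS] to arbitrary isolated singularities. For $q=d-1$ the hypothesis is automatic, and we recover Klee's theorem for $n\ge d+d^2/4$. Thus the least number of vertices beyond which the conjecture always holds is $\Theta(d^2)$.

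### Method

We use an elementary identity that can also be read through a technique of [MNS]: to study a squarefree module modulo generic linear forms, compute the Koszul homology of each piece of its squarefree filtration. There this is used in high degrees, where the higher homology vanishes. The identity concerns the Stanley–Reisner ideal in low degrees, where the higher homology survives. It shows that the upper bound fails if the first homology of the pieces dominates in the middle degree (Section 2).

The rest of the proof realizes this situation. Section 3 builds an Eulerian complex from any up-set in $\mathbb N^r$ whose complement is tiled by axis-parallel lines. Sections 4 and 5 construct a suitable up-set, first with a signed tiling and then with a genuine one. The idea of using extra coordinates to turn weak tilings into genuine ones comes from Gruslys, Leader, Tan and Tomon [GLTa, GLTo]. We prove the version we need directly. Section 6 counts faces, and Section 7 proves Theorem B.

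**Notation.** We take $0\in\mathbb N$. For $u\in\mathbb N^r$, put $|u|=\sum u_t$ and $u!=\prod u_t!$. An *up-set* is a set closed under increasing coordinates. A *line in direction $t$* is obtained by fixing all coordinates except the $t$-th and letting that coordinate take all values.

## 2. Generic linear forms and the upper bound

Let $\Delta$ have dimension $d-1$ and $n$ vertices, and let $\nu_i$ be its number of $i$-element nonfaces. Let $I\subset S=\Bbbk[x_1,\dots,x_n]$ be its Stanley–Reisner ideal over an infinite field. Let $\Theta$ consist of $d$ generic linear forms.

The squarefree filtration of $I$ has one factor $\Bbbk G=x^G\Bbbk[x_v:v\in G]$ for each nonface $G$. As computed in [MNS, §8], for $|G|\le d$ the module $\operatorname{Tor}_t^S(\Bbbk G,S/\Theta S)$ has dimension $\binom{d-|G|}{t}$ and lies in degree $|G|+t$. Larger $G$ contribute nothing in degrees at most $d$.

The graded Euler characteristic of the Koszul complex of $\Theta$ on $I$ is $(1-z)^d\operatorname{Hilb}(I,z)$. Its coefficient in degree $i\le d$ is therefore
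$$\delta_i:=\binom{n-d+i-1}{i}-h_i(\Delta)=\sum_{t=0}^{i}(-1)^t\binom{d-i+t}{t}\nu_{i-t}.\tag{1}$$
This identity can also be checked directly from the definition of the $h$-vector.

Recall that
$$f_{j-1}=\sum_i\binom{d-i}{d-j}h_i,\tag{2}$$
and that Eulerian complexes satisfy $h_i=h_{d-i}$ [K2]. The cyclic polytope has $\delta_i=0$ for $i\le d/2$. So an Eulerian complex with all $\delta_i\ge0$ satisfies the conjecture.

For $d=2k$, however, (1) reads
$$\delta_k=\nu_k-(k+1)\nu_{k-1}+\cdots .$$
We will construct an Eulerian complex in which the second term dominates.

## 3. Eulerian complexes from line tilings

### Self-dual families

Call a family $\mathcal F$ of subsets of a finite set *self-dual* if the polynomial $\sum_{G\in\mathcal F}\prod_{v\in G}y_v$ is invariant under the simultaneous substitution $y_v\mapsto-1-y_v$. Self-duality is preserved by disjoint unions and by differences of nested families. It is also preserved by joins
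$$\mathcal F*\mathcal F'=\{G\cup G':G\in\mathcal F,\ G'\in\mathcal F'\}$$
of families on disjoint ground sets.

If $\mathcal F$ is a simplicial complex and $G\in\mathcal F$, the coefficient of $\prod_{v\in G}y_v$ after the substitution is
$$\sum_{G\subseteq H\in\mathcal F}(-1)^{|H|}=(-1)^{|G|+1}\tilde\chi(\operatorname{lk}G).$$
For $G\notin\mathcal F$ it is zero. Hence a pure complex of odd dimension is Eulerian if and only if it is self-dual.

Let $C$ be a cycle graph. A proper subset $G$ of its vertices induces a union of paths, called *runs*. Put
$$\ell_C(G)=\tfrac12\bigl(|G|+\#\{\text{runs with an odd number of vertices}\}\bigr).$$
This is the largest size of an independent subset of $G$. In particular, deleting a vertex lowers it by $0$ or $1$. On the full vertex set, put $\ell_C=\infty$.

For $0\le2j<|C|$, define
$$\Sigma_j(C)=\{G:\ell_C(G)\le j\},\qquad E_j(C)=\{G:\ell_C(G)=j\}.$$
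We have $\Sigma_0(C)=\{\varnothing\}$. For $j\ge1$, Gale's evenness condition, in the form given by Shephard [Sh], says that $\Sigma_j(C)$ is the boundary complex of a cyclic $2j$-polytope. So all the families $\Sigma_j(C)$ and $E_j(C)$ are self-dual. The facets of $\Sigma_j(C)$ have $2j$ elements and lie in $E_j(C)$.

### The construction

Fix $k\ge1$ and disjoint linearly ordered sets $V_0,V_1,\dots,V_r$, where $r\ge1$. Assume that $m=|V_0|\ge3$ is odd and that $|V_t|>2k$ for $t\ge1$. Let $V$ be their union, and let $C_t$ be the cycle obtained by closing up $V_t$.

For $G\subset V$ with $|G|\le2k$, write $G_t=G\cap V_t$. The *address* of $G$ is
$$u(G)=\bigl(\ell_{C_1}(G_1),\dots,\ell_{C_r}(G_r)\bigr)\in\mathbb N^r .$$

**Proposition 1.** Let $Q\subseteq\mathbb N^r$ be an up-set whose complement is a disjoint union of lines. There is an Eulerian complex $\Delta$ of dimension $2k-1$ on $V$ such that, for $|G|\le k$,
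$$G\notin\Delta\iff V_0\subseteq G\ \text{ and }\ u(G)\in Q .$$

*Proof.* For $t\ge1$, let $D_t$ be the cycle obtained by concatenating $V_0$ and $V_t$ and closing up. For $|G|\le2k$, put
$$L_0(G)=\ell_{C_0}(G_0)+|u(G)|,\qquad L_t(G)=\ell_{D_t}(G_0\cup G_t)+\sum_{i\ne t}u_i(G).$$
Each of these functions is monotone in $G$.

Fix the partition of the complement of $Q$ into lines. Let $\tau(u)=0$ for $u\in Q$. Otherwise let $\tau(u)$ be the direction of the line containing $u$. Define
$$\Delta=\{G\subset V:\ |G|\le2k,\ \ L_{\tau(u(G))}(G)\le k\}.$$
We have $L_t(G)\le|G|$ unless $t=0$ and $V_0\subseteq G$, in which case the value is infinite. This gives the stated description of the small nonfaces.

*Comparison of the functions $L_t$.* We claim that
$$L_{t'}(G)\le L_t(G)+1\qquad(t'\ge1,\ t\ge0).\tag{3}$$
If $G_0=V_0$, then $L_0(G)=\infty$ and $L_t(G)-|u(G)|=(m\pm1)/2$ for every $t\ge1$. So (3) holds.

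Suppose $G_0\ne V_0$. Let $\alpha,\beta\in\{0,1\}$ be the parities of the longest initial and final segments of $V_0$ contained in $G$. For $t\ge1$, define $\alpha',\beta'$ in the same way for $V_t$. Only the runs formed by these segments differ between $C_0\sqcup C_t$ and $D_t$. Hence
$$2\bigl(L_t(G)-L_0(G)\bigr)=|\beta-\alpha'|+|\beta'-\alpha|-|\alpha-\beta|-|\alpha'-\beta'|.$$
The right side lies in $\{0,2\}$ if $\alpha=\beta$, and in $\{0,-2\}$ otherwise. Which case occurs does not depend on $t$. This proves (3).

*$\Delta$ is a simplicial complex.* Let $G\in\Delta$, and obtain $G'$ by deleting one vertex. Put $t=\tau(u(G))$ and $t'=\tau(u(G'))$. If $t=t'$, then $G'\in\Delta$ by monotonicity.

Otherwise one coordinate of the address, say the $i$-th, has dropped by $1$. We have $i\ne t$, since $\tau$ is constant on each line of the partition. Thus $L_t(G')=L_t(G)-1\le k-1$. Also $t'\ne0$, since $Q$ is an up-set and $t\neq t'$. Now (3) gives $L_{t'}(G')\le k$, so $G'\in\Delta$.

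*$\Delta$ is self-dual.* Sort the faces by address. Consider a line of the partition with direction $t$ and fixed coordinates $v=(v_i)_{i\ne t}$, where $|v|\le k$. The faces with address on this line form the family
$$\Sigma_{k-|v|}(D_t)*\mathop{\ast}_{i\ne t}E_{v_i}(C_i).\tag{4}$$
The faces with a given address $u\in Q$, where $|u|\le k$, form the family
$$\Sigma_{\min(k-|u|,\,(m-1)/2)}(C_0)*\mathop{\ast}_{i=1}^rE_{u_i}(C_i).\tag{5}$$
Here we use that $m$ is odd, so that every proper subset of $V_0$ has $\ell_{C_0}\le(m-1)/2$. The families (4) and (5) are self-dual, and they partition $\Delta$.

*$\Delta$ is pure.* A member of (4) extends to a $2k$-element member of (4), by extending to a facet in each factor.

If $G$ belongs to (5), put $j=\ell_{C_0}(G_0)$ and choose $u'\ge u$ with $|u'|=k-j$. Extend $G$ to a facet of
$$\Sigma_j(C_0)*\Sigma_{u'_1}(C_1)*\cdots*\Sigma_{u'_r}(C_r).$$
This facet has $2k$ elements, address $u'\in Q$, and $L_0=k$. It therefore belongs to $\Delta$. ∎

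For the count in Section 2, we would like to take $Q=\{u:|u|\ge a\}$, with $a$ a large multiple of $r$. Its complement is finite and so contains no lines. The next two sections construct a substitute.

## 4. An approximate signed tiling

Set $\lambda=60$ and $\varepsilon=e^{-2\lambda}/4$. From now on $N$ is sufficiently large, and all implied constants are absolute. Put
$$a=\lambda N,\qquad X=\{0,\dots,a\}^N,\qquad \sigma(u)=\begin{cases}1&\text{if }|u|\ge a,\\0&\text{if }|u|<a.\end{cases}$$
Partition $[N]=T\sqcup U$ with $|U|=\lceil\sqrt N\rceil$. For $u\in\mathbb N^N$, measure the deviation from a Poisson distribution by
$$\operatorname{dev}(u)=\sum_{l\ge0}\left|\#\{t\in T:u_t=l\}-|T|e^{-\lambda}\frac{\lambda^l}{l!}\right|.$$
Changing one coordinate changes $\operatorname{dev}$ by at most $2$. Call $u$ *good* if $\operatorname{dev}(u)\le\varepsilon N$ and $u_t=0$ for some $t\in U$.

**Lemma 2.** There are functions $g_1,\dots,g_N:X\to\mathbb Z$ such that:

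- $g_t$ does not depend on $u_t$;
- $|g_t|\le(a+1)N$;
- the sum $g=\sum_tg_t$ satisfies $g(u)=\sigma(u)$ whenever $u$ is good or $|u|<a$.

*Proof.* **Step 1: a real solution.** For $u\in X$, put $Z_t(z)=e^{-\lambda z}z^{u_t}$, and let $x_0=e^{-3\lambda}/2$. Define entire functions
$$H_t(z)=
\begin{cases}
\displaystyle e^{-\lambda z}\int_0^{x_0}\prod_{i\in T\setminus\{t\}}(1-xZ_i)\,dx&\text{if }t\in T,\\[3ex]
\displaystyle\prod_{i\in T}(1-x_0Z_i)\prod_{i\in U,\ i<t}(1-z^{u_i})&\text{if }t\in U.
\end{cases}$$
The function $H_t$ does not depend on $u_t$. Integrating the derivative of $\prod_{i\in T}(1-xZ_i)$, and telescoping over $U$, gives
$$\sum_{t=1}^Nz^{u_t}H_t(z)=1-\prod_{i\in T}(1-x_0Z_i)\prod_{i\in U}(1-z^{u_i}).\tag{6}$$
The right side equals $1$ when $u$ lies in
$$Y=\{u\in X:u_t=0\text{ for some }t\in U\}.$$

Define
$$\phi_t(u)=\sum_{0\le l\le|u|-u_t-a}[z^l]H_t(z).$$
This real function does not depend on $u_t$, and it vanishes when $|u|<a$. Summing the coefficients of (6) in degrees at most $|u|-a$ shows that $\phi:=\sum_t\phi_t$ equals $\sigma$ on $Y$.

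**Step 2: bounds at good points.** Let $u$ be good and $|z|=1$. We have $|Z_t|\le e^\lambda$, and
$$\sum_{l\ge0}e^{-\lambda}\frac{\lambda^l}{l!}\,e^{-\lambda z}z^l=e^{-\lambda}.$$
Therefore
$$\Bigl|\sum_{t\in T}Z_t-|T|e^{-\lambda}\Bigr|\le e^\lambda\varepsilon N=\tfrac14e^{-\lambda}N.$$
If $T'\subseteq T$ omits at most one element, it follows for large $N$ that $\operatorname{Re}\sum_{t\in T'}Z_t\ge e^{-\lambda}N/2$.

The inequality $|1-w|\le\exp(-\operatorname{Re}w+|w|^2/2)$ now gives, for $0\le x\le x_0$,
$$\prod_{t\in T'}|1-xZ_t|\le\exp\bigl(-\tfrac12xe^{-\lambda}N+\tfrac12x^2e^{2\lambda}N\bigr)\le\exp\bigl(-\tfrac14xe^{-\lambda}N\bigr).$$
For $t\in T$ we get $|H_t|\le e^\lambda x_0\le1$. For $t\in U$ we get
$$|H_t|\le2^{|U|}\exp(-x_0e^{-\lambda}N/4)\le1.$$
By Cauchy's estimate, every coefficient of $H_t$ has absolute value at most $1$. So $|\phi_t(u)|\le aN$ at good points.

**Step 3: rounding.** Let $\pi_t$ be the operator on functions on $X$ that substitutes $u_t=0$. These operators commute. Put
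$$\rho_t=\pi_t\prod_{i<t}(1-\pi_i),\qquad \psi_{it}=\rho_i\phi_t\quad(i<t).$$
The function $\psi_{it}$ depends on neither $u_i$ nor $u_t$.

Note that $\sum_{i\le t}\rho_i=1-\prod_{i\le t}(1-\pi_i)$ and $(1-\pi_t)\phi_t=0$. Hence $\phi_t=\sum_{i\le t}\rho_i\phi_t$, and $\rho_i\phi_t=0$ for $i>t$. It follows that
$$\phi_t-\sum_{i<t}\psi_{it}+\sum_{i>t}\psi_{ti}=\rho_t\phi.\tag{7}$$
The value $(\rho_t\phi)(u)$ is an integer combination of values of $\phi$ at points $v\le u$. Since $Y$ is closed downwards, (7) is integer-valued on $Y$.

Writing $\{\cdot\}$ for the fractional part, define
$$g'_t=\phi_t-\sum_{i<t}\{\psi_{it}\}+\sum_{i>t}\{\psi_{ti}\}.$$
Then $g'_t$ is independent of $u_t$, is integer-valued on $Y$, and differs from $\phi_t$ by at most $N$. Also $\sum_tg'_t=\phi$. All the $\phi_t$ vanish on the downward closed set $\{|u|<a\}$, so the $\psi_{it}$ and the $g'_t$ vanish there too.

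Finally, let $g_t=g'_t$ on each line of $X$ in direction $t$ that contains a good point, and let $g_t=0$ elsewhere. Good points lie in $Y$, so these functions have all the required properties. ∎

Let $B$ be the up-set generated by the points where the approximation fails:
$$B=\{u\in\mathbb N^N:\ u\ge v\text{ for some }v\in X\text{ with }g(v)\ne\sigma(v)\}.$$

**Lemma 3.** There is an absolute constant $\kappa>0$ such that
$$\sum_{\substack{u\in B\\|u|\le a+\varepsilon N/4}}\frac1{u!}\le e^{-\kappa\sqrt N}\,\frac{N^a}{a!}.$$

*Proof.* Take $u$ in the sum, and $v\le u$ as in the definition of $B$. By Lemma 2, $v$ is not good and $|v|\ge a$. Hence $u$ and $v$ differ in at most $\varepsilon N/4$ coordinates. It follows that either $u$ has no zero coordinate in $U$, or $\operatorname{dev}(u)>\varepsilon N/2$.

Give $\mathbb N^N$ the distribution with independent Poisson coordinates of mean $\lambda$. The first event has probability at most $(1-e^{-\lambda})^{\sqrt N}$. For the second, note that
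$$\mathbb E\operatorname{dev}\le\sum_{l\ge0}\sqrt{Ne^{-\lambda}\lambda^l/l!}=O(\sqrt N).$$
The bounded differences inequality [McD] gives $\Pr(\operatorname{dev}\ge\mathbb E\operatorname{dev}+y)\le e^{-y^2/(2N)}$ for $y>0$. So the second event has probability $e^{-\Omega(N)}$.

For $|u|\ge a$ we have $1/u!\le e^a\lambda^{-a}\Pr(u)$. Stirling's formula gives $e^a\lambda^{-a}=O(\sqrt a)\,N^a/a!$. The lemma follows. ∎

## 5. A genuine tiling

For a finite family of sets, put $\operatorname{sgn}\mathcal F=\sum_{J\in\mathcal F}(-1)^{|J|}$. We regard $2^{[s]}$ as the graph of the $s$-cube.

**Lemma 4.** Let $p\ge2$, and let $\mathcal Z\subseteq2^{[p]}$ satisfy $\operatorname{sgn}\mathcal Z=0$. Then $2^{[2p+1]}\setminus\mathcal Z$ has a perfect matching.

*Proof.* Write the vertices as $(x,y,e)$, with $x,y\in\{0,1\}^p$ and $e\in\{0,1\}$. The members of $\mathcal Z$ have the form $(x,0,0)$.

Split $\mathcal Z$ into pairs $x,x'$ of opposite parity. There are at most $2^{p-1}$ pairs, so we can give each pair its own $y$ of odd parity. Match $(x,y,0)$ with $(x,y,1)$, and $(x',y,0)$ with $(x',y,1)$.

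The $p$-cubes $(x,*,0)$ and $(*,y,1)$ partition the whole cube. After removing $\mathcal Z$ and the matched vertices, each of them has lost either nothing or two vertices of opposite parity. A Hamiltonian cycle of such a $p$-cube either remains intact or breaks into paths with even numbers of vertices. In both cases the remaining vertices have a perfect matching. ∎

**Proposition 5.** Let $j\ge6\log_2N$ and $b\ge1$ be integers, and put $s=4j+7$. Let
$$Q^*=\{(u,v)\in\mathbb N^N\times\mathbb N^s:\ |u|\ge a,\ \ v_i\ge b\text{ for all }i\}.$$
There is an up-set $Q\subseteq\mathbb N^{N+s}$ whose complement is a disjoint union of lines and which satisfies
$$Q^*\subseteq Q\subseteq Q^*\cup(B\times\mathbb N^s).$$

*Proof.* Put $\mu=(a+1)N^2$, so that $|g|\le\mu$.

**Step 1: nested complexes with prescribed signed counts.** For large $N$,
$$\binom{2j}{j}\ge2^j\ge N^6\ge(aN+1)\mu.$$
Choose disjoint families $\mathcal S_0,\dots,\mathcal S_{aN}$, each consisting of $\mu$ subsets of $[2j]$ of size $j$.

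For $0\le i\le aN+1$, let $\mathcal C_i$ consist of the sets $J\cup J'$ such that:

- $J\subseteq[2j]$ either has size less than $j$ or belongs to $\mathcal S_0\cup\dots\cup\mathcal S_{i-1}$;
- $J'\subseteq\{2j+1,2j+2\}$.

These are nested simplicial complexes. They are cones, so $\operatorname{sgn}\mathcal C_i=0$.

For $J\in\mathcal S_i$, adding $J$ to $\mathcal C_i$ changes the signed count by $(-1)^j$. Adding instead the three sets $J$, $J\cup\{2j+1\}$ and $J\cup\{2j+2\}$ changes it by $-(-1)^j$. These choices can be made independently for different $J$. So for $0\le i\le aN$ and each integer $\gamma$ with $|\gamma|\le\mu$, there is a simplicial complex $K(i,\gamma)$ with
$$\mathcal C_i\subseteq K(i,\gamma)\subseteq\mathcal C_{i+1},\qquad\operatorname{sgn}K(i,\gamma)=\gamma.$$

For $u\in X$, define
$$K_u=\begin{cases}
K(|u|,g(u))&\text{if }u\in B,\\
\{\varnothing\}&\text{if }u\notin B\text{ and }|u|\ge a,\\
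\text{the empty family}&\text{if }u\notin B\text{ and }|u|<a.
\end{cases}$$
Then $\operatorname{sgn}K_u=g(u)$ for every $u\in X$, and $\varnothing\in K_u$ whenever $|u|\ge a$.

Moreover, $u\le u'$ implies $K_u\subseteq K_{u'}$. This is immediate if $u\notin B$. If $u\in B$ and $u'\ne u$, then $u'\in B$ and
$$K_u\subseteq\mathcal C_{|u|+1}\subseteq\mathcal C_{|u'|}\subseteq K_{u'}.$$

**Step 2: the up-set.** For $(u,v)\in\mathbb N^N\times\mathbb N^s$, put $\bar u_t=\min(u_t,a)$ and $J(v)=\{i:v_i<b\}$. Define
$$Q=\{(u,v):J(v)\in K_{\bar u}\}.$$
Increasing $u$ enlarges $K_{\bar u}$, and increasing $v$ shrinks $J(v)$. Hence $Q$ is an up-set. The two inclusions follow from the definition of $K_u$, because $|u|\ge a$ if and only if $|\bar u|\ge a$, and $u\in B$ if and only if $\bar u\in B$.

**Step 3: the lines.** Let $p=2j+3$, so that $s=2p+1$. Among the subsets of $[p]$ containing $p$, there are $2^{p-2}\ge\mu$ of each parity. None belongs to any $K_u$. From these subsets choose $N$ disjoint pools, each containing $(a+1)N$ sets of each parity.

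From the $t$-th pool choose a family $\mathcal H_t(u)$ with
$$\operatorname{sgn}\mathcal H_t(u)=-g_t(u).$$
Make the choice depend only on $t$ and the value $g_t(u)$. In particular, $\mathcal H_t(u)$ does not depend on $u_t$.

For each $u\in X$, the disjoint union
$$K_u\sqcup\mathcal H_1(u)\sqcup\dots\sqcup\mathcal H_N(u)\subseteq2^{[p]}$$
has signed count zero. By Lemma 4, we can fix a perfect matching $\mathcal M_u$ of its complement in $2^{[s]}$.

The complement of $Q$ is now partitioned into the following sets:

- for each $t\in[N]$, the points $(u,v)$ with $J(v)\in\mathcal H_t(\bar u)$;
- for each $i\in[s]$, the points $(u,v)$ for which $\mathcal M_{\bar u}$ matches $J(v)$ along an edge in direction $i$.

A set of the first kind is invariant under changing $u_t$. A set of the second kind is invariant under changing $v_i$. So each is a disjoint union of parallel lines. ∎

## 6. Proof of Theorem A

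### Parameters

Let $d=2k$. Put $M=2k+1$ and $R=\lfloor n/M\rfloor$. The hypothesis gives $R\le k/1250$. By choosing $c_0$ large, we may assume that $R$, and hence $k$, is as large as needed. Set
$$j=\lceil6\log_2R\rceil,\qquad s=4j+7,\qquad N=R-s-1,\qquad a=60N.$$
For $b\in\{180s,180s+1\}$, put
$$A=a+sb,\qquad m=k-1-A.$$
Since $s$ is odd, we can choose $b$ so that $m$ is odd. As $sb=O(\log^2N)$, we have
$$A+1\le a+\varepsilon N/4,\qquad A+1\le61R\le k/20.\tag{8}$$
In particular $3\le m<k$.

Take $|V_0|=m$ and $|V_t|=M$ for $1\le t<N+s$. Put the remaining vertices in $V_{N+s}$. Its size is $n-m-(R-2)M$, which lies between $M$ and $3M$.

Let $Q$ be given by Proposition 5, and let $\Delta$ be the Eulerian complex given by Proposition 1. Every set with fewer than $m$ elements is a face. In particular $\Delta$ has $n$ vertices, and any two of them form an edge.

The nonfaces of size at most $k$ are the sets $V_0\cup G$ with $G\subseteq V\setminus V_0$, $|G|\le A+1$ and $u(G)\in Q$. Call such a nonface *regular* if $u(G)\in Q^*$, and *exceptional* otherwise.

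### Regular nonfaces

Call an independent set of the graph $C_1\sqcup\dots\sqcup C_{N+s}$ *basic* if it has $a$ vertices in the first $N$ cycles together, and $b$ vertices in each of the last $s$ cycles. Let $W$ be the number of basic sets.

Since $\ell_C$ is the independence number, $u(G)\in Q^*$ exactly when $G$ contains a basic set. So there are no regular nonfaces of size less than $k-1$, and exactly $W$ of size $k-1$.

Let $W'$ be the number of regular nonfaces of size $k$. For these, $G$ is a basic set with one vertex added. At most $2AW$ such sets fail to be independent. An independent one contains $a+1$ or $b+1$ basic sets, according to where the extra vertex lies. Thus
$$W'\le\Bigl(2A+\frac{NM}{a+1}+\frac{3sM}{b+1}\Bigr)W\le\Bigl(\frac k{10}+\frac M{30}\Bigr)W\le\frac k5W.\tag{9}$$

Choosing the vertices of a basic set one at a time gives
$$W\ge\frac{(NM-3a)^a}{a!}\left(\frac{(M-3b)^b}{b!}\right)^{s}\ge e^{-O(\log^3N)}\,M^A\,\frac{N^a}{a!}.\tag{10}$$
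Here we used $(1-180/M)^a\ge(1-180/M)^M\ge e^{-360}$, together with $M-3b\ge M/2$ and $s,b=O(\log N)$.

### Exceptional nonfaces

Let $V_0\cup G$ be exceptional of size $k-i$, so that $|G|=A+1-i$. Let $(w,w')\in\mathbb N^N\times\mathbb N^s$ list the sizes $|G\cap V_t|$.

This vector is coordinatewise at least $u(G)$, and $u(G)\in B\times\mathbb N^s$. Hence $w\in B$. By (8), $|w|\le a+\varepsilon N/4$.

For given $(w,w')$, the number of choices of $G$ is at most
$$\frac{M^{|w|}}{w!}\cdot\frac{(3M)^{|w'|}}{w'!}=M^{A+1-i}\,\frac1{w!}\,\frac{3^{|w'|}}{w'!}.$$
By Lemma 3 and (10), the number of exceptional nonfaces of size $k-i$ is therefore at most
$$M^{A+1-i}e^{3s}e^{-\kappa\sqrt N}\frac{N^a}{a!}\le\omega WM^{1-i},\qquad\text{where }\ \omega=e^{-\kappa\sqrt N+O(\log^3N)}.\tag{11}$$
We may assume that $\omega\le10^{-3}$.

### Comparison with the cyclic polytope

The binomial coefficients on the right side of (1) are at most $M^t/t!$. By (11), the exceptional nonfaces contribute to $\delta_{k-i}$ an amount of absolute value at most
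$$\sum_{t\ge0}\frac{M^t}{t!}\,\omega WM^{1-i-t}=e\,\omega WM^{1-i}.\tag{12}$$
The regular nonfaces contribute $W'-(k+1)W$ to $\delta_k$, and $W$ to $\delta_{k-1}$. They contribute nothing in lower degrees.

Fix $1\le l\le k$. By (2) and the symmetry of the two $h$-vectors,
$$\frac{f_{k+l-1}(\Delta)-f_{k+l-1}(n,d)}{\binom kl}=-\sum_{i=0}^k\beta_i\,\delta_{k-i},$$
where $\beta_0=1$ and, for $i\ge1$,
$$0\le\beta_i=\frac{\binom{k+i}{k-l}+\binom{k-i}{k-l}}{\binom kl}\le\Bigl(\frac{k+1}2\Bigr)^i+1\le\Bigl(\frac M2\Bigr)^i.$$
In particular $\beta_1\le(k+3)/2$. Using (9) and (12), we obtain
$$\frac{f_{k+l-1}(\Delta)-f_{k+l-1}(n,d)}{\binom kl}\ge W\Bigl(k+1-\frac k5-\frac{k+3}2-2e\,\omega M\Bigr)>0.$$
This proves part 1.

### Odd $d$

Let $d=2k-1$. After doubling $c_0$, the hypothesis on $(n,d)$ allows us to apply part 1 to $(n+1,d+1)$. Let $\Delta$ be the resulting complex. Each vertex link of $\Delta$ is Eulerian, has dimension $d-1$, and has $n$ vertices.

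Each vertex link of the cyclic $(d+1)$-polytope with $n+1$ vertices is a sphere in which all $(k-1)$-subsets of the $n$ vertices are faces. By (1), (2) and symmetry, its face numbers are $f_i(n,d)$. So for $k-1\le i\le d-1$,
$$\sum_vf_i(\operatorname{lk}_\Delta v)=(i+2)f_{i+1}(\Delta)>(i+2)f_{i+1}(n+1,d+1)=(n+1)f_i(n,d).$$
Some vertex link therefore has more than $f_i(n,d)$ faces of dimension $i$. ∎

## 7. Proof of Theorem B

We may assume that the field is infinite. Put $c=n-d$.

For a set $G$ of $j\le q$ vertices, let $I_G$ be the Stanley–Reisner ideal of $\operatorname{lk}G$ in the polynomial ring on all $n-j$ remaining vertices. If $G$ is a nonface, let $I_G$ be the unit ideal. For $0\le i\le d-j$, put
$$\delta_i(G)=[z^i]\,(1-z)^{d-j}\operatorname{Hilb}(I_G,z),\qquad\eta_i(G)=\delta_i(G)\Big/\binom{d-j}{i}.$$
We prove by downward induction on $j$ that all $\eta_i(G)$ are nonnegative and that
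$$\eta_{i+1}(G)\ge j\,\eta_i(G)\qquad(0\le i<d-j).\tag{13}$$

**Case 1: $G$ is a nonface, or $j=q$.** The quotient by $I_G$ is zero or Cohen–Macaulay of dimension $d-j$. Reducing modulo $d-j$ generic linear forms shows that $\delta_i(G)$ is the Hilbert function of a homogeneous ideal in $c$ variables. By passing to an initial ideal, we may take this ideal to be monomial.

Count pairs $(w,x)$, where $w$ is a degree-$i$ monomial of the ideal and $x$ is a variable. Weight each pair by the exponent of $x$ in $xw$. Each $w$ contributes $c+i$, and each product $xw$ receives at most $i+1$. Hence $(i+1)\delta_{i+1}(G)\ge(c+i)\delta_i(G)$, so
$$\eta_{i+1}(G)\ge\frac{c+i}{d-j-i}\,\eta_i(G)\ge j\,\eta_i(G).$$

**Case 2: $G$ is a face and $j<q$.** Each $l$-element nonface of $\operatorname{lk}G$ gives an $(l-1)$-element nonface for exactly $l$ of the sets $G\cup\{v\}$. Substituting this into the alternating sum in (1) gives
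$$\sum_{v\notin G}\delta_i(G\cup\{v\})=(i+1)\delta_{i+1}(G)+(d-j-i)\delta_i(G).$$
This is the analogue for nonfaces of McMullen's identity for vertex links [M]. Equivalently,
$$\sum_{v\notin G}\eta_i(G\cup\{v\})=(d-j)\bigl(\eta_i(G)+\eta_{i+1}(G)\bigr).$$
Since $\eta_0(G)=0$, the case $i=0$ gives $\eta_1(G)\ge0$. For $0\le i\le d-j-2$, the induction hypothesis gives
$$\eta_{i+1}(G)+\eta_{i+2}(G)\ge(j+1)\bigl(\eta_i(G)+\eta_{i+1}(G)\bigr).$$
Induction on $i$ now yields both nonnegativity and (13).

Taking $G=\varnothing$ shows that $\delta_i\ge0$ for all $i\le d$. Both assertions of the theorem follow from Section 2. ∎

**Remark.** The constant $c_0$ supplied by the proof is enormous, and the excess over the cyclic polytope is small in relative terms. The argument does not determine the smallest dimension of a counterexample. Nor does it decide the conjecture for Eulerian complexes that are also normal pseudomanifolds.

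## References

[GLTa] V. Gruslys, I. Leader and T. S. Tan, *Tiling with arbitrary tiles*, Proc. London Math. Soc. 112 (2016), 1019–1039.

[GLTo] V. Gruslys, I. Leader and I. Tomon, *Partitioning the Boolean lattice into copies of a poset*, arXiv:1609.02520.

[HN] P. Hersh and I. Novik, *A short simplicial h-vector and the Upper Bound Theorem*, Discrete Comput. Geom. 28 (2002), 283–289.

[K1] V. Klee, *On the number of vertices of a convex polytope*, Canad. J. Math. 16 (1964), 701–720.

[K2] V. Klee, *A combinatorial analogue of Poincaré's duality theorem*, Canad. J. Math. 16 (1964), 517–531.

[KN] S. Klee and I. Novik, *Face enumeration on simplicial complexes*, in Recent Trends in Combinatorics, Springer, 2016; arXiv:1505.06380.

[McD] C. McDiarmid, *On the method of bounded differences*, in Surveys in Combinatorics 1989, Cambridge University Press, 148–188.

[M] P. McMullen, *The maximum numbers of faces of a convex polytope*, Mathematika 17 (1970), 179–184.

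[MNS] E. Miller, I. Novik and E. Swartz, *Face rings of simplicial complexes with singularities*, arXiv:1001.2812.

[N] I. Novik, *Upper bound theorems for homology manifolds*, Israel J. Math. 108 (1998), 45–82.

[NS] I. Novik and E. Swartz, *Face numbers of pseudomanifolds with isolated singularities*, Math. Scand. 110 (2012), 198–222.

[Sh] G. C. Shephard, *A theorem on cyclic polytopes*, Israel J. Math. 6 (1968), 368–372.

[St] R. P. Stanley, *The upper bound conjecture and Cohen–Macaulay rings*, Studies in Appl. Math. 54 (1975), 135–142.
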